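\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Dt}{\mathrm D_t}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\Up}{\Upsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf Asymptotic stability of every inclined linear stratification for the incompressible porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The incompressible porous medium equation has a steady state with linear density for every direction of the density gradient. If the level lines are not horizontal, this state carries a Couette flow, and for half of the directions heavy fluid lies above light fluid. We prove that all these inclined states are asymptotically stable, including the top-heavy ones. On $\R^2$ this holds for small $H^s$ perturbations with any $s>2$, and the slope of the level lines decays like $t^{-1}$. On $\T\times\R$ we prove nonlinear inviscid damping for small $H^5$ perturbations: the density converges to its monotone rearrangement at the rate $t^{-1}$, and the cross-stream velocity decays like $t^{-2}$. For the Euler equations, damping of this kind requires Gevrey regularity. The proof has three ingredients: a complex form of Darcy's law, coordinates that absorb the displacement of particles along the shear, and a bounded Fourier weight that controls all echoes. The estimates close with $L^2$-in-time bounds alone.
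\end{abstract}

\tableofcontents

\section{Introduction}

A fluid of density $\rho$ that moves through a porous medium by Darcy's law obeys the incompressible porous medium (IPM) equation
\begin{equation}\label{ipm}
\partial_t\rho+U\cdot\nabla\rho=0,\qquad U=-\nabla p-(0,\rho),\qquad \nabla\cdot U=0 .
\end{equation}
For $\gamma\in[0,\pi]$ we introduce the rotated coordinates
\[
x=x_1\cos\gamma+x_2\sin\gamma,\qquad y=-x_1\sin\gamma+x_2\cos\gamma ,
\]
and denote by $e_x$ the unit vector in the $x$ direction. Then
\begin{equation}\label{steady}
\rho_\gamma=-y,\qquad U_\gamma=(\sin\gamma)\,y\,e_x,\qquad p_\gamma=\tfrac12(\cos\gamma)\,y^2
\end{equation}
is a steady state. Up to reflection and normalization, every nonconstant linear density is of this form. The case $\gamma=0$ is the stable stratification $-x_2$. The case $\gamma=\pi$ is the inverted stratification $x_2$, which is exponentially unstable already at the linear level. For $0<\gamma<\pi$ we call \eqref{steady} \emph{inclined}. If $\gamma>\pi/2$, its density increases with height.

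Let $0<\gamma<\pi$ and $b=\cot\gamma$. We multiply time by $\sin\gamma$, divide the velocity and the pressure by $\sin\gamma$, and write vectors in the $(x,y)$ frame. With $\rho=-y+\theta$ and $U=(y,0)+u$, the perturbation solves
\begin{equation}\label{pert}
\begin{cases}
\partial_t\theta+y\,\partial_x\theta+u\cdot\nabla\theta=u^2,\\[1mm]
u=(u^1,u^2)=-\nabla p-\theta\,(1,b),\qquad \nabla\cdot u=0 .
\end{cases}
\end{equation}
Here $u$ is the Leray projection of $-\theta(1,b)$. Every $b\in\R$ occurs, and $b<0$ is the top-heavy range.

\subsection{Known Results}

The local theory of \eqref{ipm} is due to C\'ordoba, Gancedo and Orive \cite{CGO}. Elgindi \cite{El} proved that $-x_2$ is asymptotically stable on $\R^2$ and $\T^2$, and Castro, C\'ordoba and Lear \cite{CCL} treated the periodic channel. The regularity was lowered by Bianchini, Crin-Barat and Paicu \cite{BCP}, Jo and Kim \cite{JK}, and Park \cite{Pa}. Bianchini, Jo, Park and Wang \cite{BJPW} reached $H^s$, $s>2$, on $\T\times\R$. The same range on $\R^2$ was recently obtained by Li and Li \cite{LL} and, independently, by Bianchini, Crin-Barat, Shou and Wang \cite{BCSW}. It cannot be extended to $s=2$, by a result of Bianchini, C\'ordoba and Mart\'inez-Zoroa \cite{BCM}. These theorems concern a fluid at rest, with horizontal level lines and with density decreasing upward.

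On the other side, Kiselev and Yao \cite{KY} proved instability of horizontal stratifications at low regularity, and Banihashemi, Mohammadkhani and Nguyen \cite{BMN} proved nonlinear instability for profiles that increase with height. Top-heavy layers also drive the known singularities from smooth data. These were constructed with a force in \cite{CM,ABC}, and without a force by Zheng \cite{Zh} and Dai \cite{Da}. In Zheng's construction a slightly tilted layer amplifies the next one by a factor exponential in the reciprocal of the tilt. For the vertical state $\gamma=\pi/2$ in a slab \emph{with diffusion}, linear stability goes back to Gill \cite{Gi}. We know of no nonlinear stability theorem for an inclined state of \eqref{ipm}.

Since \eqref{pert} describes a perturbation of Couette flow, it belongs to the theory of inviscid damping. For the Euler equations on $\T\times\R$, nonlinear inviscid damping was proved by Bedrossian and Masmoudi \cite{BM} for Gevrey data; see \cite{IJ,MZ2} for other monotone shears. Deng and Masmoudi \cite{DM} showed that Gevrey regularity is needed, because of a cascade of echoes. The results we know for a density transported by Couette flow without diffusion also assume Gevrey data. These include the Boussinesq equations on the time scale $\ep^{-2}$ \cite{BBCD} and the Stokes-transport system \cite{SZZ}.

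This leaves two questions. Which linear stratifications are stable, and in particular can an arbitrarily small tilt suppress the Rayleigh--Taylor instability for all time? If it can, is finite regularity enough?

\subsection{Main theorems}

We write $[\,\cdot\,]_{1/2}$ for the H\"older seminorm of order $1/2$.

\begin{Theorem}\label{thm:plane}
Let $b\in\R$ and $s>2$. There are $\ep,C>0$, depending only on $b$ and $s$, with the following property. If $\theta_0\in H^s(\R^2)$ and $\ep_0:=\|\nabla\theta_0\|_{H^{s-1}}\le\ep$, then \eqref{pert} has a unique global solution $\theta\in C([0,\infty);H^s)$, and
\begin{equation}\label{main1}
\sup_{t\ge0}\|(\nabla\theta,\nabla u)(t)\|_{L^2\cap L^\infty}
+\|(\partial_x\theta,\nabla u^2)\|_{L^2(0,\infty;L^2)}\le C\ep_0 .
\end{equation}
Moreover, for all $t\ge0$,
\begin{equation}\label{main2}
\|(\partial_x\theta,\nabla u^2)(t)\|_{L^\infty}\le\frac{C\ep_0}{1+t},
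\qquad
[\theta(t)]_{1/2}+[u(t)]_{1/2}\le\frac{C\ep_0}{(1+t)^{1/3}} .
\end{equation}
\end{Theorem}

Next let $(x,y)\in\T\times\R$. If $\|\partial_y\theta_0\|_{L^\infty}<1$, each level set $\{\rho_0=-v\}$ of $\rho_0=-y+\theta_0$ is a graph over $\T$. Let $\bar y(v)$ be its mean height. The monotone rearrangement $\rho_*=\rho_*(y)$ of $\rho_0$ is defined by $\rho_*(\bar y(v))=-v$.

\begin{Theorem}\label{thm:cyl}
Let $b\in\R$ and let $s\ge5$ be an integer. There are $\ep,C>0$, depending only on $b$ and $s$, with the following property. If $\ep_0:=\|\theta_0\|_{H^s(\T\times\R)}\le\ep$, then \eqref{pert} has a unique global solution $\theta\in C([0,\infty);H^s)$. For all $t\ge0$ it satisfies $\|(\nabla\theta,\nabla u)(t)\|_{L^\infty}\le C\ep_0$ and
\begin{equation}\label{main3}
\|\rho(t)-\rho_*\|_{L^2\cap L^\infty}\le\frac{C\ep_0}{1+t},
\qquad
\|(u^1+\theta,\,u^2)(t)\|_{L^2\cap L^\infty}\le\frac{C\ep_0}{(1+t)^{2}} .
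\end{equation}
In particular, $U=(y+u^1,u^2)$ converges to the shear flow $(-\rho_*,0)$.
\end{Theorem}

We make three comments.
\begin{itemize}
\item Theorem~\ref{thm:plane} and \cite{LL,BCSW} together cover all the states \eqref{steady} except $\gamma=\pi$, in the same range $s>2$. Thus the exactly inverted stratification is the only unstable one. Our proof does not cover $\gamma=0$, because its constants depend on $b$. We do not prove that $s>2$ is necessary for inclined states.
\item Theorem~\ref{thm:cyl} gives the rates of \cite{BM} at finite regularity and identifies the limit from the datum. We have not optimized the condition $s\ge5$.
\item The norms are dictated by the linearized problem. Let $\xi=(k,\eta)$ be dual to $(x-ty,y)$ and put $\xi_t=(k,\eta-kt)$. The linearization of \eqref{pert} is $\partial_t\widehat\theta=|\xi_t|^{-2}\big(k(\eta-kt)-bk^2\big)\widehat\theta$, so
\begin{equation}\label{linear}
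|\xi_t|\,\widehat\theta(t,\xi)=e^{-b\int_0^t\beta(\tau,\xi)\dd\tau}\,|\xi|\,\widehat\theta_0(\xi),
\qquad \beta(t,\xi):=\frac{k^2}{|\xi_t|^2},\qquad \int_0^\infty\beta\dd\tau\le\pi .
\end{equation}
Hence $\nabla\theta$ does not decay, and higher derivatives grow. On $\R^2$ the linear flow is not even uniformly bounded from $H^s$ to $L^2$. This is why Theorem~\ref{thm:plane} is stated in homogeneous norms.
\end{itemize}

\subsection{Difficulties and strategy of the proof}

Formula \eqref{linear} explains the linear stability of top-heavy states. The shear sweeps each wave vector through the unstable directions, and the gradient gains at most a factor $e^{\pi|b|}$. The nonlinear problem has three difficulties.

The first is that $\nabla\theta$ and $\nabla u$ do not decay, so the Lipschitz norm of $u$ is not integrable in time. We use instead the combination $V=u^1+\theta-iu^2$. It solves a Cauchy--Riemann equation whose source is a multiple of $\partial_x\theta$, and so it gains the factor $\sqrt\beta$ over $\nabla\theta$.

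The second is the echoes. Heuristically, a mode of the Euler equations that passes its critical time $t=\eta/k$ leaves a permanent displacement across the shear, and this feeds the cascade. In \eqref{pert} the displacement across the shear is $\theta$ itself, and it is undone after the critical time. We make this cancellation automatic by following the level lines of the density, as is done for $\gamma=0$ in \cite{LL,BCSW}. The remaining echoes are weak enough for a \emph{bounded} Fourier weight. Weights that decrease near the critical time go back to Alinhac's ghost weight \cite{Al}, and were used for shear flows in \cite{Zi}. Versions that include neighboring frequencies appear in the viscous theory \cite{MZ1,WZ}.

The third arises on $\R^2$. Long waves displace particles along the shear by an unbounded amount, which spoils regularity in the frame $x-t(y-\theta)$. We therefore choose a transverse coordinate $r$ for which $z=x-tr$ is exactly constant along trajectories. This is a pointwise version of the time-averaged coordinate of \cite{BM}. It creates a new commutator, which we absorb with one more weight.

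As in \cite{LL}, the outcome is an energy inequality in which every nonlinear term is bounded by the energy times the square of a dissipation norm. Section~\ref{sec:plane} treats $\R^2$, Section~\ref{sec:cyl} treats $\T\times\R$, and Section~\ref{sec:proof} proves the theorems.

\section{The weighted energy on the plane}\label{sec:plane}

From now on we shift time so that the initial time is $t=1$. In this section $\theta\in C([1,T];H^\infty(\R^2))$ solves \eqref{pert}, and
\[
\sigma=s-1>1,\qquad \delta=\min\{\tfrac14,\tfrac{\sigma-1}2\},\qquad c=1+ib .
\]
Implicit constants depend only on $s$ and $b$.

\subsection{Construction of the energy}

\paragraph{Darcy's law in complex form.}
Let $\Dt=\partial_t+(y+u^1)\partial_x+u^2\partial_y$ and
\[
v=-\rho=y-\theta,\qquad V=u^1+\theta-iu^2,\qquad a=\re V .
\]
Since $\nabla\cdot u=0$ and $\partial_yu^1-\partial_xu^2=b\,\partial_x\theta-\partial_y\theta$, we have
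\begin{equation}\label{complex}
\Dt v=0,\qquad \Dt x=v+a,\qquad \Dt y=-\im V,\qquad (\partial_x+i\partial_y)V=-c\,\partial_xv .
\end{equation}

\paragraph{Coordinates.}
Let $F\in C^1([1,T];H^\infty)$ solve $\Dt(tF)=tu^2-u^1$ with $F(1)=0$, and set
\[
r=y-F,\qquad z=x-tr,\qquad \zeta=r-v=\theta-F,\qquad e=a-\zeta .
\]
Then $\Dt z=0$, and therefore $\Dt r=e/t$. As long as $|\partial_yF|\le1/2$, the map $(x,y)\mapsto(z,r)$ is a smooth diffeomorphism. We regard $F,\zeta,V$ as $H^\infty$ functions of $(z,r)$, so that
\begin{equation}\label{coords}
x=z+tr,\qquad y=r+F,\qquad v=r-\zeta ,
\end{equation}
and $\Dt=\partial_t+t^{-1}e\,\partial_r$. Put
\[
\partial_\perp=\partial_r-t\partial_z,\qquad \nabla_t=(\partial_z,\partial_\perp).
\]
The subscripts $z,r,\perp$ denote the corresponding derivatives. By \eqref{coords},
\begin{equation}\label{chain}
\partial_y=\frac{1}{1+F_\perp}\,\partial_\perp,\qquad
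\partial_x=\partial_z-\frac{F_z}{1+F_\perp}\,\partial_\perp,\qquad
\dd x\dd y=(1+F_\perp)\dd z\dd r .
\end{equation}
Multiplying the last equation in \eqref{complex} by $1+F_\perp$ gives
\begin{equation}\label{ell}
V_z+iV_\perp=c\,(F_z+\zeta_z)+c\,(\zeta_zF_\perp-F_z\zeta_\perp)+F_zV_\perp-F_\perp V_z .
\end{equation}

\paragraph{Unknowns.}
We call the solution \emph{admissible} if $|\partial_yF|\le1/2$ and $|\zeta_r|\le1/2$ on $[1,T]$. For such a solution we define
\[
G=(F_z,P,N,J),\qquad N=\zeta_r,\qquad P=\frac{t\zeta_z}{1-N},\qquad J=\frac{1+F_\perp}{1-N}-1 .
\]
Thus
\begin{equation}\label{algebraic}
t\zeta_z=P-PN,\qquad \zeta_\perp=N-t\zeta_z,\qquad F_\perp=J-N-JN .
\end{equation}
Differentiating $\Dt\zeta=e/t$ and $\Dt F=-\im V-e/t$, we find
\[
\Dt N=\frac{e_r}t(1-N),\qquad \Dt\zeta_z=\frac{e_z}t(1-N),\qquad
\Dt F_z=-\im V_z-\frac{e_z}t(1+F_\perp+tF_z).
\]
The flow preserves $\dd x\dd y$, so $\Dt(1+F_\perp)=-t^{-1}e_r(1+F_\perp)$. Hence $\Dt J=0$. Using $e_r=a_r-N$ and $e_z=a_z-P(1-N)/t$, we also obtain
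\[
\Dt P=\frac Pt+e_z+\frac{Pe_r}t=a_z+\frac{Pa_r}{t}.
\]
With $A:=t^{-1}a_r=a_z+t^{-1}a_\perp$, these equations read
\begin{equation}\label{system}
\partial_tG+t^{-1}e\,\partial_rG+t^{-1}(0,0,N-N^2,0)=L+Q,
\end{equation}
where
\[
L=(-\im V_z-t^{-1}e_z,\ a_z,\ A,\ 0),\qquad
Q=(-t^{-1}e_zF_\perp-e_zF_z,\ PA,\ -NA,\ 0).
\]

\paragraph{The weight.}
Hats now denote the Fourier transform in $(z,r)$, and $\xi=(k,\eta)$ is the dual variable. We write
\[
\mu=\eta-kt,\qquad \xi_t=(k,\mu),\qquad \beta=\frac{k^2}{|\xi_t|^2},\qquad q=\frac\mu t,\qquad w=\frac{|\eta|}{t^2}.
\]
The symbol of $\nabla_t$ is $i\xi_t$, so $|\widehat{f_z}|=\sqrt\beta\,|\widehat{\nabla_tf}|$. The function
\[
\kappa(q)=|q|^{-1/2}\jb q^{1/2-\sigma}
\]
is integrable on $\R$. Denoting by $\angle\in[0,\pi]$ the angle between two vectors, we set
\[
m_\beta=\angle(\xi,\xi_t)=\int_0^t\beta\dd\tau,\qquad
m_\kappa=-\operatorname{sgn}(\eta)\int_0^{q}\kappa(\tau)\dd\tau,\qquad
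m=m_\beta+m_\kappa-\delta^{-1}t^{-\delta}.
\]
Then $m$ is bounded, it is absolutely continuous in $t$, and
\begin{equation}\label{Ups}
\partial_tm=\Up:=\beta+w\,\kappa(q)+t^{-1-\delta}.
\end{equation}
Let $\|\cdot\|$ be the $H^\sigma$ norm in $(z,r)$, and let $\|f\|_\Up=\|\sqrt\Up\jb\xi^\sigma\widehat f\,\|_{L^2}$. The energy and the dissipation are
\[
\cE(t)=\|G(t)\|,\qquad \cD(t)=\|G(t)\|_\Up .
\]
Note that $t^{-1}\cE\le t^{-(1+\delta)/2}\cE\le\cD$.

\subsection{Estimates for the energy}

\begin{Proposition}\label{prop:plane}
There are $\ep_1,C_1>0$, depending only on $s$ and $b$, such that every admissible solution with $\cE\le\ep_1$ on $[1,T]$ satisfies
\[
\sup_{1\le t\le T}\cE(t)^2+\int_1^T\cD(t)^2\dd t\le C_1\,\cE(1)^2 .
\]
\end{Proposition}

\subsubsection{Elementary estimates and Fourier notation}

A prime denotes evaluation at $\xi'=(k',\eta')$. We put $d=\xi-\xi'=(k_d,\eta_d)$ and $d_t=(k_d,\mu_d)$, where $\mu_d=\mu-\mu'$. For nonnegative functions, the Cauchy--Schwarz inequality gives
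\begin{equation}\label{CS}
\iint K(\xi,\xi')h_1(\xi)h_2(\xi')h_3(d)\dd\xi\dd\xi'
\le\|h_2\|_{L^2}\|h_3\|_{L^2}\Big(\int h_1(\xi)^2\int K^2\dd\xi'\dd\xi\Big)^{1/2}.
\end{equation}
Since $\sigma>1$, the space $H^\sigma$ is an algebra and $\|\widehat f\|_{L^1}\lesssim\|f\|$.

For $t\ge1$, the linear map $\xi\mapsto(q,\eta)$ preserves measure, and $\jb\xi\approx\jb{(q,\eta)}$. From $k=(\eta-\mu)/t$ we get
\begin{equation}\label{equiv}
|\xi_t|\approx t(w+|q|),\qquad
\beta+t^{-2}\approx\frac{w^2}{w^2+q^2}+t^{-2},\qquad
t^{-1}|\xi|\lesssim(\sqrt\beta+t^{-1})|\xi_t| .
\end{equation}

\begin{Lemma}\label{lem:weight}
For $t\ge1$ and $\varrho>0$,
\begin{gather}
\int\jb{\xi'}^{-2\sigma}\beta'\dd\xi'\lesssim t^{-2},\qquad
\int\jb{\xi-\xi'}^{-2\sigma}\beta'\dd\xi'\lesssim\Up(t,\xi),\label{echo}\\
\int_{|q|\ge\varrho}|\widehat f|\dd\xi\lesssim t^{-1}\kappa(\varrho)\,\|f_\perp\| .\label{tail}
\end{gather}
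\end{Lemma}

\begin{proof}
We start with the second bound in \eqref{echo}. By \eqref{equiv}, it suffices to estimate
\[
\iint\jb{(q-q',\eta-\eta')}^{-2\sigma}\frac{w'^2}{w'^2+q'^2}\dd q'\dd\eta' .
\]
On the region $|\eta'|>2|\eta|$ we integrate first in $q'$. This gives at most $C\int\jb{\eta'}^{-2\sigma}|\eta'|\,t^{-2}\dd\eta'\lesssim t^{-2}$. Taking $\xi=0$, we obtain the first bound in \eqref{echo}. On the region $|\eta'|\le2|\eta|$ we have $w'\le2w$, and we integrate first in $\eta'$. This gives at most
\[
C\int\jb{q-q'}^{1-2\sigma}\frac{w^2}{w^2+q'^2}\dd q'
\lesssim\frac{w^2}{w^2+q^2}+w\jb q^{1-2\sigma},
\]
where the two terms come from $|q'|\ge|q|/2$ and $|q'|<|q|/2$. Since $\jb q^{1-2\sigma}\le\kappa(q)$, both terms are $O(\Up)$.

For \eqref{tail}, we use $|\widehat f|=|\widehat{f_\perp}|/(t|q|)$, the Cauchy--Schwarz inequality and
\[
\int_{|q|\ge\varrho}q^{-2}\jb\xi^{-2\sigma}\dd\xi
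\lesssim\int_{|q|\ge\varrho}q^{-2}\jb q^{1-2\sigma}\dd q\lesssim\kappa(\varrho)^2 .\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:product}
For real-valued $f,g,\phi$,
\begin{align}
\int\jb\xi^{2\sigma}|\widehat g|\,|\widehat{f\phi_z}|\dd\xi&\lesssim\|g\|_\Up\,\|f\|\,\|\nabla_t\phi\|,\label{prod1}\\
\|\sqrt\beta\,\jb\xi^\sigma\widehat{fg}\|_{L^2}&\lesssim\|f\|\,\|g\|_\Up+\|g\|\,\|f\|_\Up .\label{prod2}
\end{align}
\end{Lemma}

\begin{proof}
We have $\jb\xi^\sigma\lesssim\jb d^\sigma+\jb{\xi'}^\sigma$. Therefore \eqref{prod1} follows from \eqref{CS} and \eqref{echo}, with the kernel $K=(\jb d^{-\sigma}+\jb{\xi'}^{-\sigma})\sqrt{\beta'}$. For \eqref{prod2}, call the output frequency $\xi'$ and test against an $L^2$ function of $\xi'$. If $\xi$ is the larger input frequency, we apply \eqref{CS} with $K=\jb d^{-\sigma}\sqrt{\beta'}$.
\end{proof}

Let $\Lambda\ge1$ be a constant to be chosen, and define
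\[
M=e^{-\Lambda m},\qquad
(f,g)_M=\re\int M\jb\xi^{2\sigma}\widehat f\cdot\overline{\widehat g}\dd\xi,\qquad
h=\jb\xi^\sigma|\widehat G| .
\]
The weight $M$ is bounded above and below by positive constants that depend on $\Lambda$. We also use
\begin{equation}\label{Theta}
\Theta=1+\Big(\frac{\jb d}{\jb{\xi'}}\Big)^{\sigma-1},\qquad
\jb d^{\vartheta-\sigma}\Theta\lesssim\jb d^{\vartheta-\sigma}+\jb{\xi'}^{\vartheta-\sigma}\quad(0\le\vartheta\le1).
\end{equation}
The inequality follows by separating the cases $\jb d\le\jb{\xi'}$ and $\jb d>\jb{\xi'}$.

\begin{Lemma}\label{lem:comm}
For real-valued $g$,
\[
|(g\,\partial_rG,G)_M|\le C_\Lambda\iint hh'\,|\widehat g(d)|\,\big(\Theta|d|+|\eta'|\,|m-m'|\big)\dd\xi\dd\xi' .
\]
The same bound holds with $(\partial_r,\eta')$ replaced by $(\partial_z,k')$. Only the boundedness of $m$ is used.
\end{Lemma}

\begin{proof}
Let $W=M\jb\xi^{2\sigma}$. Since $g$ is real, exchanging $\xi$ and $\xi'$ shows that the left side is at most
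\[
C\iint|W\eta'-W'\eta|\,|\widehat g(d)|\,|\widehat G(\xi)|\,|\widehat G(\xi')|\dd\xi\dd\xi' .
\]
The integrand is symmetric, so we may assume $|\xi'|\le|\xi|$. Writing $W\eta'-W'\eta=(W-W')\eta'-W'\eta_d$, we get
\[
|W\eta'-W'\eta|\le C_\Lambda\Big(\jb\xi^{2\sigma-1}\jb{\xi'}|d|+\jb{\xi'}^{2\sigma}|\eta'|\,|m-m'|\Big).
\]
It remains to divide by $\jb\xi^\sigma\jb{\xi'}^\sigma$ and to note that $(\jb\xi/\jb{\xi'})^{\sigma-1}\lesssim\Theta$.
\end{proof}

Finally, the triangle inequality for angles gives
\begin{equation}\label{angle}
|m_\beta-m_\beta'|\le\angle(\xi,\xi')+\angle(\xi_t,\xi'_t),
\qquad\text{and}\qquad \angle(X,X')\le\pi\,\frac{|X-X'|}{|X'|}
\end{equation}
for any nonzero vectors $X,X'$.

\subsubsection{The proof of Proposition~\ref{prop:plane}}

\paragraph{Estimates for the velocity.}
We regard $V$ as an $\R^2$-valued function. The symbol of $\partial_z+i\partial_\perp$ is then $|\xi_t|$ times a unitary matrix. By \eqref{algebraic} and the algebra property,
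\begin{equation}\label{Ebound}
\|\nabla_tF\|+\|\nabla_t\zeta\|+\|\zeta_r\|+t\|\zeta_z\|\lesssim\cE .
\end{equation}
The quadratic terms in \eqref{ell} therefore have norm at most $C\cE(\|F_z\|+\|\zeta_z\|+\|\nabla_tV\|)$. For small $\ep_1$ this gives
\begin{equation}\label{Vbound}
\|\nabla_tV\|\lesssim\|F_z\|+\|\zeta_z\|\lesssim\cE .
\end{equation}
Using \eqref{algebraic} again,
\[
|\widehat{F_z}|=\sqrt\beta\,|\widehat{\nabla_tF}|\le2\sqrt\beta\,|\widehat G|+\sqrt\beta\,|\widehat{JN}|,
\qquad
|\widehat{\zeta_z}|\le t^{-1}|\widehat G|+t^{-1}|\widehat{PN}| .
\]
By \eqref{prod2} and $t^{-1}\cE\le\cD$, the terms containing $JN$ and $PN$ are $O(\cE\cD)$ in $L^2(\jb\xi^{2\sigma}\dd\xi)$. Together with \eqref{Vbound}, this yields
\begin{equation}\label{Dbound}
\|F_z\|+\|\zeta_z\|+\|\nabla_tV\|+\|e_z\|\lesssim\cD,\qquad \|e_\perp\|\lesssim\cE .
\end{equation}
Returning to \eqref{ell}, we obtain the pointwise bound
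\begin{equation}\label{pointwise}
|\widehat{\nabla_tV}|+|\widehat{e_z}|\le C\sqrt\Up\,|\widehat G|+\mathcal R,
\qquad \|\jb\xi^\sigma\mathcal R\|_{L^2}\lesssim\cE\cD .
\end{equation}
None of these constants depends on $\Lambda$.

\paragraph{The energy identity.}
By \eqref{system} and \eqref{Ups},
\begin{equation}\label{identity}
\frac12\frac{\mathrm d}{\mathrm dt}(G,G)_M+\frac\Lambda2\int M\Up h^2\dd\xi=I_1+I_2+I_3+I_4,
\end{equation}
where
\[
I_1=(L,G)_M,\quad I_2=(Q,G)_M,\quad I_3=-t^{-1}(N-N^2,N)_M,\quad I_4=-t^{-1}(e\,\partial_rG,G)_M .
\]
We understand \eqref{identity} in integrated form. Since the solution is smooth and $M$ is bounded, the identity shows in particular that $\cD\in L^2(1,T)$.

\paragraph{Estimates for $I_1$.}
We have $|\widehat L|\lesssim(\sqrt\beta+t^{-1})(|\widehat{\nabla_tV}|+|\widehat{e_z}|)$. So \eqref{pointwise} gives
\[
|I_1|\le C_0\int M\Up h^2\dd\xi+C_\Lambda\,\cE\cD^2,
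\]
with $C_0$ independent of $\Lambda$. We fix $\Lambda=2C_0+2$. From here on, implicit constants may depend on $\Lambda$.

\paragraph{Estimates for $I_2$ and $I_3$.}
The terms $Pa_z$ and $Na_z$ contribute $O(\cE\cD^2)$ to $I_2$, by \eqref{prod1} and \eqref{Dbound}. The other terms in $Q$ are $e_zF_z$, $t^{-1}e_zF_\perp$, $t^{-1}Pa_\perp$ and $t^{-1}Na_\perp$. Each has $H^\sigma$ norm $O(\cD^2)$, by \eqref{Ebound}, \eqref{Dbound} and $t^{-1}\cE\le\cD$. Hence $|I_2|\lesssim\cE\cD^2$.

Since $|(N^2,N)_M|\lesssim\cE\,(N,N)_M$, we have $I_3\le0$ for small $\ep_1$.

\paragraph{Estimates for $I_4$.}
Let $\Omega=\{|\eta'|>2|d|\}$. On $\Omega$, the numbers $\eta$ and $\eta'$ have the same sign and comparable size. Outside $\Omega$ we have $|\eta'||m-m'|\lesssim|d|$. Also, $|\eta'|\angle(\xi,\xi')\le\pi|d|$ everywhere. Thus Lemma~\ref{lem:comm} and \eqref{angle} give $|I_4|\lesssim I_{4,1}+I_{4,2}+I_{4,3}$, where
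\begin{gather*}
I_{4,1}=\iint hh'\,\Theta\,\frac{|d|}{t}\,|\widehat a(d)|,\qquad
I_{4,2}=\iint hh'\,\Theta\,\frac{|d|}{t}\,|\widehat\zeta(d)|,\\
I_{4,3}=\iint_\Omega hh'\,S\,|\widehat e(d)|,\qquad
S=\frac{|\eta|}{t}\Big(\angle(\xi_t,\xi_t')+|m_\kappa-m_\kappa'|\Big).
\end{gather*}

For $I_{4,1}$, the last bound in \eqref{equiv} gives $t^{-1}|d||\widehat a(d)|\lesssim(\sqrt{\beta(d)}+t^{-1})|\widehat{\nabla_ta}(d)|$. We apply \eqref{CS} with $K=\jb d^{-\sigma}\Theta\,(\sqrt{\beta(d)}+t^{-1})$. By \eqref{Theta} and \eqref{echo}, $\int K^2\dd\xi'\lesssim\Up(\xi)$. Hence
\[
I_{4,1}\lesssim\cD\,\cE\,\|\nabla_ta\|\lesssim\cE\cD^2 .
\]

For $I_{4,2}$, put $g(d)=(|d|+t|k_d|)|\widehat\zeta(d)|$. By \eqref{Ebound}, $\|\jb d^\sigma g\|_{L^2}\lesssim\cE$. Moreover,
\[
|d|\,|\widehat\zeta(d)|\le\min\Big\{1,\frac{|d|}{t|k_d|}\Big\}\,g(d)\le t^{-\delta}\jb d^\delta|k_d|^{-\delta}g(d).
\]
We apply \eqref{CS} with $K=t^{-1-\delta}\jb d^{\delta-\sigma}\Theta\,|k_d|^{-\delta}$. Since $2\delta<1$ and $2\sigma-2\delta>2$, \eqref{Theta} gives $\int K^2\dd\xi'\lesssim t^{-2-2\delta}$. Hence
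\[
I_{4,2}\lesssim t^{-1-\delta}\cE^3\le\cE\cD^2 .
\]

For $I_{4,3}$, let $\Omega_0=\{|\mu|\le2|\mu_d|,\ |\mu'|\le2|\mu_d|\}$. We claim that on $\Omega$
\begin{equation}\label{claim}
S\lesssim\sqrt\Up\,|k_d|+\sqrt{\Up\Up'}\,|\mu_d|+\frac{|\eta|}{t}\mathbf 1_{\Omega_0}.
\end{equation}
This is clear on $\Omega_0$, because $S\lesssim|\eta|/t$. Outside $\Omega_0$, the numbers $\mu$ and $\mu'$ have the same sign and $1/2\le\mu/\mu'\le2$. Consequently,
\[
\frac{|\eta|}{t}|m_\kappa-m_\kappa'|\lesssim w\kappa(q)\,|\mu_d|\lesssim\sqrt{\Up\Up'}\,|\mu_d| .
\]
For the angle we use $|\eta|/t\lesssim\sqrt\Up\,|\xi_t|$ and consider two cases outside $\Omega_0$.

\emph{Case 1:} $\angle(\xi_t,\xi_t')\le\pi/2$. Then
\[
|\xi_t|\,\angle(\xi_t,\xi'_t)\lesssim\frac{|\xi_t\wedge\xi_t'|}{|\xi_t'|}=\frac{|d_t\wedge\xi_t'|}{|\xi_t'|}\le|k_d|+\sqrt{\beta'}\,|\mu_d| .
\]

\emph{Case 2:} $\angle(\xi_t,\xi_t')>\pi/2$. Then $|\xi_t|,|\xi_t'|\le|d_t|$. As we are outside $\Omega_0$, this forces $|\mu_d|\le|k_d|$. Thus $|\xi_t|\le2|k_d|$.

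This proves \eqref{claim}. By Young's inequality and \eqref{Dbound}, the first two terms in \eqref{claim} contribute at most
\[
C\cD\,\cE\,\|\widehat{e_z}\|_{L^1}+C\cD^2\|\widehat{e_\perp}\|_{L^1}\lesssim\cE\cD^2 .
\]
For the third term we use $hh'\le h^2+h'^2$, $|\eta|\approx|\eta'|$ and \eqref{tail}. Its contribution is at most
\[
C\int h^2\,\frac{|\eta|}{t}\Big(\int_{|\mu_d|\ge|\mu|/2}|\widehat e(d)|\dd d\Big)\dd\xi
\lesssim\|e_\perp\|\int h^2\,w\kappa(q)\dd\xi\lesssim\cE\cD^2 .
\]
Hence $|I_4|\lesssim\cE\cD^2$.

\paragraph{Collection of the estimates.}
Inserting these bounds into \eqref{identity}, we arrive at
\[
\frac12\frac{\mathrm d}{\mathrm dt}(G,G)_M+\int M\Up h^2\dd\xi\le C\,\cE\cD^2 .
\]
Since $M\approx1$, the right side is absorbed when $\ep_1$ is small. Integration in time completes the proof.\qed

\section{Density coordinates on the cylinder}\label{sec:cyl}

In this section $\sigma=s-1\ge4$, and $\theta\in C([1,T];H^\infty(\T\times\R))$ solves \eqref{pert} with $|\partial_y\theta|\le1/2$. Integrals in $k$ are now sums over $\mathbb Z$. We write $\bar f$ for the mean of $f$ in $z$, and $f_{\neq}=f-\bar f$.

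\subsection{The equations}

There are no long waves on the cylinder, and we can use the density itself as a coordinate. We take
\[
r=v,\qquad z=x-tv,\qquad F=y-r=\theta .
\]
This is \eqref{coords} with $\zeta=0$, so \eqref{chain} holds and \eqref{ell} becomes
\begin{equation}\label{ellc}
V_z+iV_\perp=cF_z+F_zV_\perp-F_\perp V_z .
\end{equation}
By \eqref{complex}, we now have $\Dt=\partial_t+a\,\partial_z$ and $\Dt F=-\im V$. Conservation of area gives $\Dt(1+F_\perp)=-a_z(1+F_\perp)$. Thus $G:=\nabla_tF$ satisfies
\begin{equation}\label{systemc}
\partial_tG+a\,\partial_zG=-(\im V_z,\,a_z)-a_zG .
\end{equation}
The quadratic term in \eqref{ellc} equals $F_zV_r-F_rV_z$, and its mean is $\partial_r\overline{F_zV}$. Averaging \eqref{ellc} and integrating in $r$, we find
\begin{equation}\label{mean}
\bar V=-i\,\overline{F_zV}=-i\,\overline{F_zV_{\neq}} .
\end{equation}
Since $\partial_tF=-\im\big((1+iF_z)V\big)$, it follows that $\bar F$ is independent of time.

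\subsection{Estimates for the energy}

We replace the weights of Section~\ref{sec:plane} by
\[
m=\sum_{l\in\mathbb Z}\jb l^{-3}m_\beta(t,k-l,\eta)-t^{-1},\qquad
\Up=\partial_tm=\sum_{l\in\mathbb Z}\jb l^{-3}\beta(t,k-l,\eta)+t^{-2},
\]
and define $\cE,\cD,M,h$ as before.

\begin{Proposition}\label{prop:cyl}
There are $\ep_1,C_1>0$, depending only on $s$ and $b$, such that if $\cE\le\ep_1$ on $[1,T]$, then
\[
\sup_{1\le t\le T}\cE(t)^2+\int_1^T\cD(t)^2\dd t\le C_1\,\cE(1)^2 .
\]
\end{Proposition}

\begin{proof}
For $k'\ne0$ we have $\beta'=\jb{t-\eta'/k'}^{-2}$ and $|k'|\ge1$. Therefore
\begin{equation}\label{peetre}
\beta(t,k',\eta')\le2\jb{\eta-\eta'}^2\beta(t,k',\eta),\qquad \beta(t,k',\eta')\le2\jb{\eta'}^2t^{-2}.
\end{equation}
Integrating in $\eta'$ and summing in $k'$, we deduce that
\begin{equation}\label{echoc}
\int\big(\jb{\xi-\xi'}^{-6}+\jb{\xi'}^{-6}\big)\beta'\dd\xi'\lesssim\Up(t,\xi).
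\end{equation}
In particular, \eqref{prod1} remains true.

From \eqref{ellc} and $|\widehat{F_z}|=\sqrt\beta\,|\widehat G|$ we get, for small $\ep_1$,
\[
\|\nabla_tV\|\lesssim\|F_z\|\le\min\{\cE,\cD\},\qquad
|\widehat{\nabla_tV}|\le|c|\sqrt\beta\,|\widehat G|+\mathcal R,\qquad \|\jb\xi^\sigma\mathcal R\|_{L^2}\lesssim\cE\cD .
\]
For $k\ne0$ we have $|\widehat V|\le|\widehat{V_z}|=\sqrt\beta\,|\widehat{\nabla_tV}|$. Hence \eqref{mean} gives $\|\bar V\|\lesssim\cD^2$.

We now pair \eqref{systemc} with $G$ in $(\cdot,\cdot)_M$. As for $I_1$, the linear term is at most $C_0\int M\Up h^2+C_\Lambda\cE\cD^2$, and we fix $\Lambda=2C_0+2$. The term $a_zG$ contributes $O(\cE\cD^2)$ by \eqref{prod1}.

It remains to treat the transport term. By \eqref{angle},
\[
|k'|\,|m_\beta-m_\beta'|\le\pi\big(|d|+\sqrt{\beta'}\,|d_t|\big).
\]
We apply this to the frequencies $\xi-(l,0)$ and $\xi'-(l,0)$, whose difference is still $d$. Using $|k'|\le|k'-l|+|l|$ and $0\le m_\beta\le\pi$, and summing in $l$, we obtain
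\[
|k'|\,|m-m'|\lesssim\jb d+\sqrt{\Up'}\,|d_t| .
\]
Lemma~\ref{lem:comm} then gives
\[
|(a\,\partial_zG,G)_M|\lesssim\iint hh'\,\Theta\,\jb d\,|\widehat a(d)|+\iint hh'\sqrt{\Up'}\,|\widehat{\nabla_ta}(d)| .
\]
The second integral is $O(\cE\cD^2)$ by Young's inequality. In the first we split $a=a_{\neq}+\bar a$. By \eqref{Theta} and $\sigma\ge4$,
\[
\jb d^{1-\sigma}\Theta\lesssim\jb d^{-3}+\jb{\xi-d}^{-3}.
\]
For $a_{\neq}$ we apply \eqref{CS} with $K=\jb d^{1-\sigma}\Theta\sqrt{\beta(d)}$ and use \eqref{echoc}. The result is $O(\cD\,\cE\,\|\nabla_ta\|)$. For $\bar a$ we take $K=\jb d^{1-\sigma}\Theta$, and the result is $O(\cE^2\|\bar a\|)$. Both are $O(\cE\cD^2)$. We conclude as in Proposition~\ref{prop:plane}.
\end{proof}

\section{Proof of Theorems~\ref{thm:plane} and~\ref{thm:cyl}}\label{sec:proof}

We first reduce to smooth data. The terms $y\,\partial_x\theta$ and $u^2$ add only $C\|\theta\|_{H^{s'}}^2$ to the usual energy estimate for IPM. So the standard local theory (see \cite{CGO}) applies to \eqref{pert} in $H^{s'}$ for every $s'>2$, and
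\begin{equation}\label{cont}
\frac{\mathrm d}{\mathrm dt}\|\theta\|_{H^{s'}}\le C_{s',b}\big(1+\|(\nabla\theta,\nabla u)\|_{L^\infty}\big)\|\theta\|_{H^{s'}} .
\end{equation}
In particular, a solution continues as long as its Lipschitz norms stay bounded.

Suppose that the theorems hold for $\theta_0\in H^\infty$, and mollify a given $\theta_0\in H^s$. By \eqref{cont}, the corresponding solutions are bounded in $H^s$ on each compact time interval. By the $L^2$ estimate for differences, they converge there in $H^{s'}$ for $s'<s$. The rearrangements converge uniformly, and all the stated bounds pass to the limit. The local theory gives uniqueness and continuity in $H^s$. Hence we may assume that $\theta_0\in H^\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
At $t=1$ we have $F=0$ and $\zeta(z,r)=\theta_0(z+r,r)$. Thus
\[
N=(\partial_x+\partial_y)\theta_0,\qquad P=\frac{\partial_x\theta_0}{1-N},\qquad J=\frac N{1-N},
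\]
and $\cE(1)\lesssim\ep_0$.

Consider an interval $[1,T]$ on which the solution exists, is admissible and satisfies $\cE\le\ep_1$. Proposition~\ref{prop:plane} gives
\begin{equation}\label{final}
\sup_{[1,T]}\cE+\|\cD\|_{L^2(1,T)}\lesssim\ep_0 .
\end{equation}
If $\ep$ is small, then \eqref{final}, \eqref{Ebound} and \eqref{chain} imply $\cE\le\ep_1/2$ and $|\partial_yF|,|\zeta_r|\le1/4$. Recall that $\theta=F+\zeta$ and $u=(a-\theta,-\im V)$. By \eqref{chain}, \eqref{Ebound} and \eqref{Vbound},
\[
\|(\nabla\theta,\nabla u)\|_{L^2\cap L^\infty}\lesssim\cE .
\]
By continuity and \eqref{cont}, the solution is global and \eqref{final} holds with $T=\infty$. Moreover, \eqref{chain} gives
\begin{equation}\label{good}
|\partial_x\theta|+|\nabla u^2|\lesssim|F_z|+|\zeta_z|+|\nabla_tV| .
\end{equation}
Together with \eqref{Dbound}, this proves \eqref{main1}.

Next, \eqref{echo} and \eqref{Ebound} give
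\[
\|\widehat{F_z}\|_{L^1}\le\|\sqrt\beta\,\jb\xi^{-\sigma}\|_{L^2}\|\nabla_tF\|\lesssim t^{-1}\cE,
\qquad
\|\widehat{\zeta_z}\|_{L^1}\lesssim t^{-1}\cE .
\]
Functions with integrable Fourier transform form an algebra. Hence \eqref{ell} yields $\|\widehat{\nabla_tV}\|_{L^1}\lesssim t^{-1}\cE$. With \eqref{good}, this is the first bound in \eqref{main2}.

Finally, let $\phi$ be $\theta$ or $V$, so that $\|\nabla_t\phi\|\lesssim\cE$. The map $(x,y)\mapsto(x,r)$ is bi-Lipschitz, uniformly in time, and $kz+\eta r=kx+\mu r$. Therefore
\[
[\phi]_{1/2}\lesssim\int|\xi_t|^{1/2}|\widehat\phi|\dd\xi
\lesssim\cE\Big(\int|\xi_t|^{-1}\jb\xi^{-2\sigma}\dd\xi\Big)^{1/2}.
\]
By \eqref{equiv},
\[
|\xi_t|\approx t^{-1}|\eta|+t|q|\ge t^{2/3}|\eta|^{1/6}|q|^{5/6}.
\]
So the last integral is $O(t^{-2/3})$, which gives the second bound in \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
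At $t=1$, the map $(x,y)\mapsto(z,r)$ is a linear shear plus a map that is small in $H^s$. The chain rule gives $\cE(1)\lesssim\ep_0$. We repeat the continuity argument above with Proposition~\ref{prop:cyl}. The solution is global, $\cE\lesssim\ep_0$ for all time, and $\|(\nabla\theta,\nabla u)\|_{L^\infty}\lesssim\ep_0$.

For $k\neq0$, \eqref{peetre} gives $|\xi_t|^{-1}\le\sqrt\beta\lesssim\jb\eta/t$. Hence
\[
\|F_{\neq}\|_{H^{\sigma-1}}+\|F_z\|_{H^{\sigma-1}}\lesssim\ep_0\,t^{-1}.
\]
Estimating \eqref{ellc} in $H^{\sigma-1}$, we get $\|\nabla_tV\|_{H^{\sigma-1}}\lesssim\ep_0t^{-1}$, and so $\|V_{\neq}\|_{H^{\sigma-2}}\lesssim\ep_0t^{-2}$. By \eqref{mean}, $\bar V$ obeys the same bound. Since $\sigma-2\ge2$ and $V=u^1+\theta-iu^2$, this proves the second estimate in \eqref{main3}.

Because $\bar F$ is conserved, $\bar y(r)=r+\bar F(r)$ at all times. At the point with coordinates $(z,r)$ we have
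\[
\rho=-r=\rho_*(\bar y(r)),\qquad y=\bar y(r)+F_{\neq}(t,z,r).
\]
The function $\rho_*$ is Lipschitz with constant at most $2$, so $|\rho-\rho_*(y)|\le2|F_{\neq}|$. This gives the first estimate in \eqref{main3}.
\end{proof}

\end{document}
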